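\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\KK}{\mathbb K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\G}{\mathfrak g}
\newcommand{\mm}{\mathfrak m}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\CYB}{\operatorname{CYB}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Free}{\underline{\mathrm{Free}}}
\newcommand{\QLBA}{\underline{\mathrm{QLBA}}}
\newcommand{\Norm}{\underline{\mathrm{Norm}}}
\newcommand{\SC}{\underline{\mathrm{SC}}}

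\begin{document}

\title[Dequantization and unipotent tensor categories]{On the dequantization of quasi-Hopf algebras and the classification of unipotent tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the quantization of Lie quasi-bialgebras is invertible up to twists: in characteristic zero, every quasi-bialgebra deformation of an enveloping algebra comes from a Lie quasi-bialgebra, which is unique up to twist and isomorphism. The proof removes the freedom of twisting by a normalization, and applies Hensel's lemma to the prop of normalized structures. We deduce a classification of all tensor categories whose only simple object is the unit: they correspond to twist classes of pronilpotent Lie quasi-bialgebras. Such categories had been classified when they admit a fiber functor or a braiding.
\end{abstract}

\maketitle

\section{Introduction}

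A quasi-bialgebra is an algebra whose coproduct is coassociative up to conjugation by an element $\Phi$ (see \cite{Dr1}). Its modules form a monoidal category, which does not change when the structure is twisted. The classical counterpart is a Lie quasi-bialgebra $\G$, which can be twisted by elements of $\Lambda^2\G$. Enriquez and Halbout \cite{EH} constructed a universal quantization $\G\mapsto Q(\G)$ compatible with twists. Another quantization is due to Sak\'alo\v s and \v Severa \cite{SS}.

The converse problem is that of \emph{dequantization}. Is every quasi-Hopf quantized universal enveloping (QUE) algebra a twist of the quantization of a Lie quasi-bialgebra over $\KK[[\hbar]]$, and is the latter unique up to twist? Classifications of this kind are known for quasitriangular quasi-Hopf QUE algebras (Drinfeld \cite{Dr1,Dr2}) and for Hopf QUE algebras (Etingof and Kazhdan \cite{EK}). Extending dequantization to Lie quasi-bialgebras is the stated motivation of \cite{Sa}. To our knowledge it has not been achieved.

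The problem has a version without formal parameter. A tensor category is \emph{unipotent} if the unit is its only simple object. Symmetric examples are the categories of representations of prounipotent groups. Etingof and Gelaki \cite{EG} classified the unipotent categories which have a braiding, and those which have a fiber functor. A general unipotent category has neither.

We solve both problems, over any field $\KK$ of characteristic zero.

(1) Let $R$ be a complete local Noetherian $\KK$-algebra with residue field $\KK$. Then $Q$ gives a bijection between twist classes of Lie quasi-bialgebra deformations of Lie algebras over $R$, and twist classes of quasi-bialgebra deformations of enveloping algebras over $R$. This includes all quasi-Hopf QUE algebras (Theorem \ref{thm:main} and Corollary \ref{cor:QUE}).

(2) Equivalence classes of unipotent tensor categories over $\KK$ are in bijection with twist classes of pronilpotent Lie quasi-bialgebras. Every tensor functor between such categories comes from a twist and a morphism of Lie quasi-bialgebras (Theorem \ref{thm:unip}). No finiteness assumption is made on the Lie algebras.

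The method is that of Enriquez and Etingof \cite{EE}. They observed that if the semiclassical limit is surjective as a morphism of props, then Hensel's lemma forces any quantization morphism to be an isomorphism. This does not apply directly to quasi-bialgebras, because twisting by an arbitrary element introduces parameters which the semiclassical limit does not see. Our main step is to single out a class of \emph{normal} quasi-bialgebras. We prove that every deformation can be twisted to a normal one, and that a normal one is recovered by universal formulas from three of its components. The semiclassical limit is then surjective for the prop of normal structures, and the argument of \cite{EE} applies.

The normalization is a gauge fixing in the manner of Kuranishi, based on the cobar cohomology which Drinfeld used in \cite{Dr1}. The one deep input is the theorem of \cite{EH}, recalled as Theorem \ref{thm:EH}. Statements such as (1) are also suggested by derived geometry, where Lie quasi-bialgebras appear as $1$-shifted Poisson structures (\cite{CPTVV,Saf}); we do not use this viewpoint.

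\section{The formalism of complete categories}

\subsection{Definition, examples}\label{sect:ex}

We treat (1), (2) and the universal formulas in a common framework.

\begin{defin}
A \emph{complete category} is a $\KK$-linear symmetric monoidal category $\cS$ whose morphism spaces carry complete separated filtrations $\Hom=F^0\supset F^1\supset\cdots$, such that composition and tensor product send $F^i\times F^j$ to $F^{i+j}$.

An object $V$ is \emph{admissible} if the symmetric powers $S^nV\subset V^{\otimes n}$ and the sums $SV=\bigoplus_{n\geq0}S^nV$, $S_+V=\bigoplus_{n\geq1}S^nV$ exist, if tensor products distribute over these sums, and if a morphism out of a tensor product of such sums lies in $F^k$ whenever its components do.
\end{defin}

The quotients $\cS/F^k$ are complete categories. A morphism which is invertible modulo $F^1$ is invertible. We write identities between morphisms using elements $x,y\in V$, and $z\in X$ with $z$ fixed means a morphism $\mathbf 1\to X$.

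\smallskip
\emph{Example} (a). Let $(R,\mm)$ be as in the introduction. The objects are the topologically free modules $\varprojlim W\otimes R/\mm^k$, and $F^k$ consists of the maps which vanish modulo $\mm^k$. All objects are admissible.

\smallskip
\emph{Example} (b). The objects are pseudocompact vector spaces $X$ (duals of discrete ones), with a filtration $X=X_0\supset X_1\supset\cdots$ by closed subspaces with zero intersection. Morphisms are continuous filtered maps, tensor products are completed, and $F^k$ consists of the maps which raise the filtration by $k$. Reduction modulo $F^1$ is passage to the associated graded. If $V=V_1$, then $V$ is admissible and $SV=\prod_n S^nV$.

\subsection{Quasi-bialgebras and Lie quasi-bialgebras}

We follow \cite{Dr1}. A \emph{quasi-bialgebra} in $\cS$ is a unital algebra $(A,m)$ with algebra morphisms $\Delta:A\to A^{\otimes2}$, $\eps:A\to\mathbf 1$ and an invertible $\Phi\in A^{\otimes3}$, such that
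\begin{gather*}
(\id\otimes\Delta)\Delta(a)\,\Phi=\Phi\,(\Delta\otimes\id)\Delta(a),\qquad
\Phi^{1,2,34}\Phi^{12,3,4}=\Phi^{2,3,4}\Phi^{1,23,4}\Phi^{1,2,3},
\end{gather*}
$\eps$ is a counit for $\Delta$, and applying $\eps$ to any factor of $\Phi$ gives $1$. Morphisms preserve all these data.

A \emph{twist} is an element $J\in A^{\otimes2}$ with $J\equiv1\bmod F^1$ and $(\eps\otimes\id)J=(\id\otimes\eps)J=1$. The twisted quasi-bialgebra $A^J$ has the same product, the coproduct $J\Delta J^{-1}$, and
$$
\Phi^J=J^{2,3}J^{1,23}\,\Phi\,(J^{1,2}J^{12,3})^{-1}.
$$
A \emph{twisted morphism} $A_1\to A_2$ is a pair $(\psi,J)$, where $J$ is a twist of $A_2$ and $\psi:A_1\to A_2^J$ is a morphism. If $c\in A_2$, $c\equiv1\bmod F^1$ and $\eps(c)=1$, then
$$
\bigl(c\,\psi(\cdot)\,c^{-1},\ (c\otimes c)J\Delta(c)^{-1}\bigr)
$$
is again a twisted morphism. We say that it is \emph{gauge equivalent} to $(\psi,J)$.

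Let $\Alt$ be the signed sum over all permutations of the tensor factors. A \emph{Lie quasi-bialgebra} $\G$ is an object $V$ with antisymmetric morphisms $\mu:V^{\otimes2}\to V$, $\delta:V\to V^{\otimes2}$ and $\vp\in V^{\otimes3}$, such that $\mu$ satisfies the Jacobi identity and
\begin{align}
\delta\mu(x,y)&=x\cdot\delta(y)-y\cdot\delta(x),\label{L1}\\
\tfrac12\Alt(\delta\otimes\id)\delta(x)&=x\cdot\vp,\label{L2}\\
\Alt(\delta\otimes\id\otimes\id)\vp&=0.\label{L3}
\end{align}
The dot is the adjoint action. The twist $\G^f$ by an antisymmetric $f\in V^{\otimes2}$ has the same bracket, and
$$
\delta^f(x)=\delta(x)+x\cdot f,\qquad \vp^f=\vp+\tfrac12\Alt(\delta\otimes\id)f-\CYB(f),
$$
where $\CYB(f)=[f^{1,2},f^{1,3}]+[f^{1,2},f^{2,3}]+[f^{1,3},f^{2,3}]$.

We call $\G$ \emph{small} if $V$ is admissible and $\delta,\vp\in F^1$. Twists of small Lie quasi-bialgebras are taken with $f\in F^1$. On both sides, two objects are in the same \emph{twist class} if one is isomorphic to a twist of the other.

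\subsection{Props and universal formulas}

Let $\Free$ be the free prop on antisymmetric generators $\mu,\delta,\vp$ of bidegrees $(2,1)$, $(1,2)$, $(0,3)$. It is spanned by directed acyclic graphs. Let $\QLBA$ be its quotient by the Jacobi identity and (\ref{L1})--(\ref{L3}). Let $\QLBA_f$ be obtained from $\QLBA$ by freely adding an antisymmetric generator $f$ of bidegree $(0,2)$.

We grade these props by giving $\mu,\delta,\vp,f$ the degrees $0,1,2,1$, and denote completions by a hat. A graph of degree $N$ with $p$ inputs has at most $p+2N$ outputs. A graph of $\Free$ with $p$ inputs, $q$ outputs and degree $N$ has $p-q+2N$ vertices. So in each bidegree, the completion of $\Free$ or $\QLBA$ is also its completion with respect to the number of vertices. We write $G^n$ for the closed span of the graphs with at least $n$ vertices.

Each of these props $\underline P$ gives a complete category $\cS(\underline P)$. Its objects are tensor products of the generating object $V$ and of the $S^nV$, $SV$, $S_+V$. Its morphisms are matrices with entries in the completed prop, filtered by degree. The bound on the number of outputs makes matrix products converge.

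Suppose that an admissible object of a complete category $\cS$ is a $\underline P$-module, and that the generators of positive degree act by elements of $F^1$. A graph of degree $N$ then evaluates to an element of $F^{\lceil N/2\rceil}$. We obtain a continuous monoidal \emph{evaluation functor} $\cS(\underline P)\to\cS$, which sends $F^1$ to $F^1$.

\subsection{The cobar complex}

Let $m_0,\Delta_0$ be the standard product and coproduct of $SV$. For $q\geq1$ set $C^q=(S_+V)^{\otimes q}$, with the differential
$$
dz=1\otimes z+\sum_{i=1}^q(-1)^i(\id^{\otimes i-1}\otimes\Delta_0\otimes\id^{\otimes q-i})z+(-1)^{q+1}z\otimes1 .
$$
Let $e$ be the projection of $C^q$ onto $V^{\otimes q}$, followed by $\Alt/q!$. Then $de=ed=0$, and $e$ induces an isomorphism from the cohomology onto $\Lambda^qV$ (see \cite{Dr1}).

This is a complex of Schur functors, and Schur functors form a semisimple category. We may therefore fix natural maps $h:C^{q+1}\to C^q$, with $h=0$ on $C^1$, such that
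\begin{equation}\label{homotopy}
dh+hd=\id-e,\qquad hdh=h .
\end{equation}
They make sense for every admissible $V$, and commute with the maps induced by morphisms $V\to V'$. We extend $e$ and $h$ to $(SV)^{\otimes q}$ by first projecting onto $C^q$.

\section{Normal quasi-bialgebras}

\subsection{The normal form}

A \emph{deformation} is a quasi-bialgebra in $\cS$ whose image in $\cS/F^1$ is isomorphic to the enveloping bialgebra, with $\Phi=1$, of a Lie algebra whose underlying object $V$ is admissible. Symmetrization identifies this enveloping bialgebra with $(SV,\Delta_0)$ as a coalgebra.

Consider a quasi-bialgebra structure on $SV$ with the standard unit and counit. We set
$$
b(x,y)=xy-yx\in C^1,\qquad D=(\Delta-\Delta_0)|_V:V\to C^2,\qquad \Psi=\Phi-1\in C^3,
$$
and $\Delta'=\Delta-\Delta_0$. We denote by $P_n:V^{\otimes n}\to SV$ the $n$-fold product.

\begin{defin}
Such a structure is \emph{normal} if

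(N1) the restriction of $P_n$ to $S^nV$ is the inclusion $S^nV\subset SV$, for all $n$;

(N2) $D$ and $\Psi$ lie in $F^1$, and $hD=0$, $h\Psi=0$.

\noindent Its \emph{symbol} is the triple $(\mu,\delta,\vp)=(eb,\,2eD,\,6e\Psi)$.
\end{defin}

The symbol is not required to be a Lie quasi-bialgebra.

\begin{lemma}\label{lemma:normal}
Every deformation $A$ has a twist which is isomorphic to a normal quasi-bialgebra.
\end{lemma}

\begin{proof}
Choose $j:V\to A$ lifting the inclusion of the Lie algebra, with $\eps j=0$. The symmetrized products of $j$ define a morphism $SV\to A$. It is invertible modulo $F^1$, hence invertible. If we use it to identify $A$ with $SV$, then the unit and counit are standard, (N1) holds, and $D,\Psi,\Delta'\in F^1$.

Assume that $hD$ and $h\Psi$ lie in $F^k$, where $k\geq1$. Twisting by $1+w$, with $w\in F^k$, does not change the product. It changes $D$ by an element of $F^k$, and it changes $\Psi$ by $dw$ modulo $F^{k+1}$. For $w=-h\Psi$, (\ref{homotopy}) shows that the new $h\Psi$ lies in $F^{k+1}$.

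Next replace $j$ by $j+u$, where $u:V\to S_+V$ lies in $F^k$. The identification of $A$ with $SV$ changes by an element of $F^k$. Since $D,\Psi\in F^1$, the effect modulo $F^{k+1}$ is to replace $D$ by $D-du$ and to leave $\Psi$ unchanged. For $u=hD$, the new $hD$ lies in $F^{k+1}$.

The successive twists and corrections of $j$ converge, and (N2) holds in the limit.
\end{proof}

\subsection{Reconstruction from the symbol}

Let $A$ be normal, with symbol $(\mu,\delta,\vp)$. Write $x^{(q)}=x^1+\cdots+x^q$ for the sum of the copies of $x\in V$ in the $q$ factors of $A^{\otimes q}$.

The pentagon identity gives
\begin{equation}\label{E1}
d\Psi=(\Delta'\otimes\id\otimes\id-\id\otimes\Delta'\otimes\id+\id\otimes\id\otimes\Delta')\Psi+\Pi,
\end{equation}
where $\Pi$ is a signed sum of products of two or three of the elements $\Psi^{1,2,34}$, $\Psi^{12,3,4}$, $\Psi^{2,3,4}$, $\Psi^{1,23,4}$, $\Psi^{1,2,3}$.

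Set $\lambda(x)=1\otimes Dx+(\id\otimes\Delta)Dx$ and $\rho(x)=Dx\otimes1+(\Delta\otimes\id)Dx$. Quasi-coassociativity on $V$ gives
\begin{equation}\label{E2}
dDx=(\Delta'\otimes\id-\id\otimes\Delta')Dx-[x^{(3)},\Psi]+\Psi\rho(x)-\lambda(x)\Psi .
\end{equation}
The identity $\Delta(b(x,y))=[\Delta x,\Delta y]$ gives
\begin{equation}\label{E3}
db(x,y)=D\mu(x,y)-[x^{(2)},Dy]+[y^{(2)},Dx]-[Dx,Dy]+\Delta'(b-\mu)(x,y).
\end{equation}
By (\ref{homotopy}) and (N2),
\begin{equation}\label{E4}
\Psi=\vp/6+h\,d\Psi,\qquad D=\delta/2+h\,dD,\qquad b=\mu+h\,db .
\end{equation}

Let $\sym_n\in\mathbb Q\mathfrak S_n$ be the symmetrizer and $s_i$ the simple transpositions. Fix $t_i\in\mathbb Q\mathfrak S_n$ such that $1-\sym_n=\sum_i(1-s_i)t_i$. For a map $\beta$ defined on $V^{\otimes2}$, let $\beta_i$ denote $\beta$ applied to the factors $i,i+1$. By (N1),
\begin{equation}\label{E5}
P_n=\sym_n+\sum_{i=1}^{n-1}\bigl(P_{n-1}\,\mu_i+m^{(n-1)}(b-\mu)_i\bigr)t_i,\qquad
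m|_{S^pV\otimes S^qV}=P_{p+q}|_{S^pV\otimes S^qV},
\end{equation}
where $m^{(n-1)}$ is the product of $n-1$ factors.

Finally, on $S^nV$ the coproduct is the product of $n$ factors $x^{(2)}+Dx$. By (N1), the terms without $D$ add up to $\Delta_0$. Hence
\begin{equation}\label{E6}
\Delta'|_{S^nV}=\text{the sum of the terms of this product which contain }D.
\end{equation}
In particular $\Delta'\in F^1$, and then $b-\mu\in F^1$ by (\ref{E3}) and (\ref{E4}).

\begin{prop}\label{prop:X}
There is a triple $X=(m,\Delta,\Phi)$ of morphisms of $\cS(\Free)$, equal to $(m_0,\Delta_0,1)$ modulo $G^1$, with the following property. Every normal quasi-bialgebra, in any complete category, is the value of $X$ at its symbol.
\end{prop}

\begin{proof}
Let $V$ be admissible, and let $\mu,\delta,\vp$ be any antisymmetric morphisms with $\delta,\vp\in F^1$. Substitute the right sides of (\ref{E1})--(\ref{E3}) into (\ref{E4}), and fix a bracketing in all iterated products. Together with (\ref{E5}) and (\ref{E6}), this is a system of equations for the unknowns
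$$
\Psi,\quad D,\quad b,\quad P_2,\ P_3,\ \dots,\quad \Delta',
$$
where $P_0$ and $P_1$ are the inclusions. We look for solutions in which $\Psi$, $D$, $b-\mu$, $\Delta'$ lie in $F^1$, and call these four quantities small.

Every term on the right of (\ref{E1}) has two small factors. The same is true in (\ref{E2}), except for $[x^{(3)},\Psi]$. It is true in (\ref{E3}), except for the three terms which are linear in $D$. In (\ref{E5}), the product $m$ occurs only together with $b-\mu$. In (\ref{E6}), every term contains $D$.

So the right sides for the small unknowns are small. Moreover, the right side for each unknown is determined modulo $F^{k+1}$ by the preceding unknowns of the list modulo $F^{k+1}$, and by all the unknowns modulo $F^k$. By successive approximation, the system has exactly one solution.

Let $X$ be given by the solution in $\cS(\Free)$. An evaluation functor takes it to a solution, and a normal quasi-bialgebra is a solution of the system attached to its symbol. Uniqueness proves the stated property. If $\mu=\delta=\vp=0$, the solution is $(m_0,\Delta_0,1)$.
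\end{proof}

\subsection{Morphisms}

\begin{lemma}\label{lemma:mor}
Let $\psi:SV_1\to SV_2$ be a morphism of normal quasi-bialgebras. Then $\psi=S\psi_1$, where $\psi_1=e\psi|_{V_1}:V_1\to V_2$.
\end{lemma}

\begin{proof}
Set $u=\psi|_{V_1}-\psi_1:V_1\to S_+V_2$. As $eu=0$, we have $u=h\,du$. Assume that $u\in F^k$, where $k\geq0$. Then $\psi\equiv S\psi_1\bmod F^k$ by (N1). Compatibility with the coproducts gives
$$
du=D_2\psi_1+\Delta_2'u-\psi^{\otimes2}D_1\equiv D_2\psi_1-(S\psi_1)^{\otimes2}D_1\mod F^{k+1}.
$$
The right side is killed by $h$, because $h$ is natural and $hD_1=hD_2=0$. So $u\in F^{k+1}$. Hence $u=0$, and (N1) gives $\psi=S\psi_1$.
\end{proof}

\section{Dequantization of quasi-bialgebras}

\subsection{The prop of normal quasi-bialgebras}

Consider the identities which say that $X$ is a normal quasi-bialgebra with symbol $(\mu,\delta,\vp)$. Let $\Norm$ be the quotient of $\widehat{\Free}$ by the closed ideal generated by their matrix entries. It is complete and separated for the filtration induced by the $G^n$.

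By Proposition \ref{prop:X}, normal structures on $SV$ are the same as $\Norm$-module structures on $V$ with $\delta,\vp\in F^1$.

\begin{lemma}\label{lemma:SC}
There is a surjective prop morphism $\SC:\QLBA\to\gr\Norm$, taking $\mu,\delta,\vp$ to their classes.
\end{lemma}

\begin{proof}
The prop $\gr\Norm$ is a quotient of $\Free$. So it is enough to check that the four relations of $\QLBA$ hold in $\Norm$ modulo $G^3$.

We compute with $X$ over $\Norm$, where (\ref{E1})--(\ref{E4}) hold. The morphisms $b,D,\Psi,\Delta'$ and $m-m_0$ lie in $G^1$. In particular, taking a commutator raises the filtration by one. So the right sides of (\ref{E1})--(\ref{E3}) lie in $G^2$, and (\ref{E4}) gives
$$
b\equiv\mu,\qquad D\equiv\delta/2,\qquad\Psi\equiv\vp/6\mod G^2 .
$$

The Jacobi identity for commutators now gives the Jacobi identity for $\mu$ modulo $G^3$. For the other relations, we apply $e$, which kills the image of $d$, and compute modulo $G^3$.

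From (\ref{E3}) we get (\ref{L1}).

In (\ref{E2}), the terms $\Psi\rho(x)$ and $\lambda(x)\Psi$ have polynomial degree $5$ modulo $G^3$, so $e$ kills them. Since $\Alt(\id\otimes\delta)\delta=-\Alt(\delta\otimes\id)\delta$, what remains is
$$
\tfrac1{12}\Alt(\delta\otimes\id)\delta(x)-\tfrac16\,x\cdot\vp\equiv0 .
$$
This is (\ref{L2}).

In (\ref{E1}), the term $\Pi$ has polynomial degree $6$ modulo $G^3$, so $e$ kills it. The other three terms contribute the same nonzero multiple of $\Alt(\delta\otimes\id\otimes\id)\vp$. This gives (\ref{L3}).
\end{proof}

\subsection{The isomorphism result}

We use the existence of quantization functors of Lie quasi-bialgebras, and their compatibility with twists, in the following form.

\begin{thm}[Enriquez--Halbout \cite{EH}]\label{thm:EH}
{\rm(i)} There is a quasi-bialgebra structure $Q$ on $SV$ in $\cS(\QLBA)$, which is the standard bialgebra structure modulo $G^1$. Modulo $G^2$, the components $V^{\otimes2}\to V$ of $m-m^{\rm op}$, $V\to V^{\otimes2}$ of $\Delta-\Delta^{\rm op}$, and $\mathbf 1\to V^{\otimes3}$ of $\Alt\Phi$ are $\mu$, $\delta$ and $\vp$.

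{\rm(ii)} Write $Q(\G)$ for the value of $Q$ at a small Lie quasi-bialgebra $\G$. For the universal pair $(\G,f)$ in $\cS(\QLBA_f)$, there exist a twist $J(f)$ of $Q(\G)$ and an isomorphism
$$
i(f):Q(\G)^{J(f)}\to Q(\G^f),
$$
which are equal to $1$ and $\id$ modulo $G^1$.
\end{thm}

\begin{lemma}\label{lemma:Q}
One can choose $Q$ to be normal. Its symbol is then $(\mu,\delta,\vp)$ modulo $G^2$, and
$$
i(f)\equiv\id\bmod F^1,\qquad J(f)\equiv1-f/2\bmod F^2 .
$$
\end{lemma}

\begin{proof}
A graph of degree $0$ contains only $\mu$. It has no more outputs than inputs, and it has an output unless it is empty. So modulo $F^1$, we have $\Phi=1$, the object $V$ is primitive, and the commutator on $V$ is $\mu$. The resulting morphism from the enveloping algebra is unitriangular with respect to the polynomial degree, hence invertible. Thus $Q$ is a deformation, and Lemma \ref{lemma:normal} applies.

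The twist and the isomorphism given by that lemma are trivial modulo $G^1$. Modulo $G^2$, such a twist changes $\Phi$ by a coboundary and does not change $\Delta$. Such an isomorphism changes $m$ and $\Delta$ by symmetric maps, and $\Phi$ by terms which have a tensor factor equal to $1$. So (i) is preserved. Property (ii) is preserved because twists and isomorphisms can be composed.

In degree $0$, the morphism $i(f)$ is an algebra automorphism which fixes $V$, so it is the identity. The degree $1$ part of $J(f)$ has no inputs and at least two outputs, so it is $cf$ for some $c\in\KK$. Compare $\Delta-\Delta^{\rm op}$ on $V$, in degree $1$, for $Q(\G)^{J(f)}$ and $Q(\G^f)$. We get $\delta(x)-2c\,x\cdot f=\delta(x)+x\cdot f$, so $c=-1/2$.
\end{proof}

From now on $Q$ is normal. Sending $\mu,\delta,\vp$ to the symbol of $Q$ defines a filtered prop morphism
$$
\underline Q:\Norm\to\widehat{\QLBA},
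$$
which takes $X$ to $Q$.

\begin{prop}\label{prop:iso}
The morphism $\underline Q$ is an isomorphism.
\end{prop}

\begin{proof}
By Lemma \ref{lemma:Q}, the composition $\gr\underline Q\circ\SC$ fixes the generators of $\QLBA$, so it is the identity. Thus $\SC$ is injective, and by Lemma \ref{lemma:SC} it is bijective. Hence $\gr\underline Q$ is bijective. Both props are complete and separated in each bidegree, so Hensel's lemma shows that $\underline Q$ is bijective.
\end{proof}

\begin{cor}\label{cor:equiv}
In any complete category, $\G\mapsto Q(\G)$ is an equivalence from the category of small Lie quasi-bialgebras to the category of normal quasi-bialgebras.
\end{cor}

\begin{proof}
Both $\underline Q$ and its inverse send $\delta$ and $\vp$ to series of positive degree. So they preserve the condition $\delta,\vp\in F^1$, and $Q$ is a bijection between the two kinds of structures on a given admissible object.

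By Lemma \ref{lemma:mor}, a morphism $Q(\G_1)\to Q(\G_2)$ has the form $S\psi_1$. Then $\psi_1$ intertwines the symbols, so it is a morphism of $\Norm$-modules. By Proposition \ref{prop:iso}, it is a morphism of Lie quasi-bialgebras. Conversely, a morphism of Lie quasi-bialgebras intertwines all universal formulas.
\end{proof}

\subsection{Twists}

A twist $f$ of $\G_2$ and a morphism $\psi_1:\G_1\to\G_2^f$ give a twisted morphism
\begin{equation}\label{standard}
\bigl(i(f)^{-1}\circ S\psi_1,\ J(f)\bigr):Q(\G_1)\to Q(\G_2).
\end{equation}

\begin{prop}\label{prop:twist}
Every twisted morphism $(\psi,J):Q(\G_1)\to Q(\G_2)$ is gauge equivalent to one of the form (\ref{standard}). If $\psi$ is invertible, so is $\psi_1$.
\end{prop}

\begin{proof}
Assume that $J\equiv J(f)\bmod F^k$ for some twist $f$ of $\G_2$. This holds for $k=1$ and $f=0$. Set
$$
\psi'=i(f)\psi,\qquad 1+w=i(f)^{\otimes2}\bigl(J\,J(f)^{-1}\bigr).
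$$
Then $\psi'$ is a morphism $Q(\G_1)\to Q(\G_2^f)^{1+w}$. We have $w\in F^k$, and $w\equiv J-J(f)\bmod F^{k+1}$.

In $\cS/F^k$, the map $\psi'$ is a morphism of normal quasi-bialgebras. By Lemma \ref{lemma:mor}, $\psi'\equiv S\psi_1\bmod F^k$, where $\psi_1=e\psi'|_{V_1}$. Let $1+\Psi_1$ and $1+\Psi_2$ be the associators of $Q(\G_1)$ and $Q(\G_2^f)$. Since $\psi'$ preserves associators and $\Psi_1\in F^1$,
$$
(S\psi_1)^{\otimes3}\Psi_1\equiv\Psi_2+dw\mod F^{k+1}.
$$
Applying $h$ and using (N2), we get $h\,dw\equiv0$. Therefore $w\equiv ew+d\,hw\bmod F^{k+1}$.

The gauge transformation by $c=1-hw$ changes $J$ by $-d\,hw$ modulo $F^{k+1}$. After it, $J\equiv J(f)+ew\bmod F^{k+1}$.

In the universal formula for $J(f)$, a term of degree at least $2$ which contains $f$ also contains a second generator of positive degree. Together with Lemma \ref{lemma:Q}, this gives
$$
J(f-2ew)\equiv J(f)+ew\mod F^{k+1}.
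$$
So the assumption now holds at order $k+1$, with $f-2ew$ in place of $f$.

The gauge transformations and the twists $f$ converge. In the limit $J=J(f)$, so $i(f)\psi$ is a morphism $Q(\G_1)\to Q(\G_2^f)$. Corollary \ref{cor:equiv} gives both assertions.
\end{proof}

Lemma \ref{lemma:normal}, Corollary \ref{cor:equiv} and Proposition \ref{prop:twist} now imply:

\begin{thm}\label{thm:main}
In any complete category, $\G\mapsto Q(\G)$ induces a bijection from the twist classes of small Lie quasi-bialgebras to the twist classes of deformations.
\end{thm}

\subsection{Quasi-Hopf QUE algebras}

In Example (a), Theorem \ref{thm:main} is statement (1) of the introduction. Take now $R=\KK[[\hbar]]$. A \emph{quasi-Hopf QUE algebra} is a deformation such that $\Alt\Phi\equiv0\bmod\hbar^2$. This condition is invariant under twists, and an antipode exists automatically (see \cite{Dr1}).

\begin{cor}\label{cor:QUE}
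The assignment $(V,\mu,\delta,\vp)\mapsto Q(V,\mu,\hbar\delta,\hbar^2\vp)$ induces a bijection between

{\rm(a)} topologically free Lie quasi-bialgebras over $\KK[[\hbar]]$, up to isomorphisms and arbitrary twists $f\in\Lambda^2V$, and

{\rm(b)} twist classes of quasi-Hopf QUE algebras.
\end{cor}

\begin{proof}
Let $\G=(V,\mu,\delta',\vp')$ be small. By (\ref{E1}) and (\ref{E4}), the element $\Alt\Phi$ of $Q(\G)$ agrees modulo $\hbar^2$ with the third component of the symbol. This component is $\vp'$ plus terms of degree at least $3$, and each such term contains two generators of positive degree. So $\Alt\Phi\equiv\vp'\bmod\hbar^2$.

Thus $Q(\G)$ is a quasi-Hopf QUE algebra exactly when $\delta'=\hbar\delta$ and $\vp'=\hbar^2\vp$ for some $\delta,\vp$. As $V$ has no torsion, $(V,\mu,\delta,\vp)$ is a Lie quasi-bialgebra. Twisting it by $f$ amounts to twisting $\G$ by $\hbar f$. We conclude by Theorem \ref{thm:main}.
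\end{proof}

\section{Classification of unipotent tensor categories}

\subsection{Local quasi-bialgebras}

A \emph{unipotent tensor category} is an essentially small $\KK$-linear abelian rigid monoidal category, with bilinear tensor product and objects of finite length, in which $\mathbf 1$ is the only simple object and $\operatorname{End}(\mathbf 1)=\KK$. Tensor functors are $\KK$-linear, exact and monoidal.

A \emph{local quasi-bialgebra} is a quasi-bialgebra $A$ in pseudocompact vector spaces, which is local as an algebra. Its maximal ideal is $\mm=\ker\eps$. We filter $A$ by the closures of the powers of $\mm$. Since $\Delta(\mm)\subset\mm\otimes A+A\otimes\mm$, this makes $A$ a quasi-bialgebra in the category of Example (b). We denote by $\Rep(A)$ the monoidal category of finite dimensional continuous $A$-modules.

The next lemma is standard reconstruction theory.

\begin{lemma}\label{lemma:rec}
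Up to equivalence, the unipotent tensor categories are the categories $\Rep(A)$, where $A$ is a local quasi-bialgebra. Every tensor functor $\Rep(A_2)\to\Rep(A_1)$ is isomorphic to the functor given by a twisted morphism $(\psi,J):A_1\to A_2$. It is an equivalence if and only if $\psi$ is invertible. Gauge equivalent twisted morphisms give isomorphic functors.
\end{lemma}

\begin{proof}
Let $\cC$ be unipotent. By \cite{Ta}, it is equivalent as an abelian category to $\Rep(A)$, where $A$ is a local pseudocompact algebra with residue field $\KK$. Let $\omega$ be the forgetful functor.

An exact functor from $\Rep(A)$ to vector spaces is represented by a projective pseudocompact module, which is free because $A$ is local. If the functor has a one-dimensional value at $\mathbf 1$, it is therefore isomorphic to $\omega$. The same applies to functors of two variables which are exact in each, with $A\otimes A$ in place of $A$ (see \cite[\S5]{De}).

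In particular, there is a natural isomorphism $\omega(Y)\otimes\omega(Z)\simeq\omega(Y\otimes Z)$. After multiplying it by an invertible element $a\otimes a'$, we may assume that it respects the unit constraints. The tensor product and the associativity constraint of $\cC$ then define $\Delta$ and $\Phi$.

If $T:\Rep(A_2)\to\Rep(A_1)$ is a tensor functor, then $\omega_1T\simeq\omega_2$. So $T$ is the restriction along a continuous algebra morphism $\psi:A_1\to A_2$, which is necessarily filtered. The monoidal structure of $T$ is given by an invertible element $J$. The unit constraints give $J\in1+\mm\otimes\mm$, so $J$ is a twist. The assertions on equivalences and gauge equivalences follow from this description.

It remains to see that $\Rep(A)$ is rigid for every local quasi-bialgebra $A$. For $Y\in\Rep(A)$, let $[Y,-]$ be the right adjoint of $-\otimes Y$ on the ind-completion. As the tensor product is exact, $[-,I]$ is exact for injective $I$. So a short exact sequence in $Y$ gives a long exact sequence of derived functors of $[Y,-]$. The higher derived functors vanish for $Y=\mathbf 1$, hence for all $Y$. Thus $[-,Z]$ is exact for all $Z$.

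By induction on the length of $Y$ and the five lemma, $Z\otimes[Y,\mathbf 1]\to[Y,Z]$ is an isomorphism. So $[Y,\mathbf 1]$ is a dual of $Y$, and it has finite length. Duals on the other side are obtained in the same way.
\end{proof}

\subsection{The classification result}

A \emph{pronilpotent Lie quasi-bialgebra} is an inverse limit $\G$ of finite dimensional nilpotent Lie algebras, with a continuous $\delta$ and an element $\vp$ satisfying (\ref{L1})--(\ref{L3}). Tensor powers are completed, and all $f\in\Lambda^2\G$ are allowed as twists.

Filter $\G$ by its closed lower central series $\G=\G_1\supset\G_2\supset\cdots$. The image of $\delta$ lies in filtration $2$. By (\ref{L1}) and induction, $\delta(\G_k)$ lies in filtration $k+1$. So $\delta\in F^1$, and clearly $\vp\in F^3$ and $f\in F^2$. Hence $\G$ is small in the category of Example (b). Continuous Lie algebra morphisms are automatically filtered.

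The graded algebra $\gr Q(\G)$ is the enveloping algebra of $\gr\G$, which is topologically generated in degree $1$. So $Q(\G)$ is a local quasi-bialgebra, and its filtration is the $\mm$-adic one. We set $\cC(\G)=\Rep(Q(\G))$.

\begin{thm}\label{thm:unip}
{\rm(i)} The assignment $\G\mapsto\cC(\G)$ induces a bijection from the twist classes of pronilpotent Lie quasi-bialgebras over $\KK$ to the equivalence classes of unipotent tensor categories over $\KK$.

{\rm(ii)} Every tensor functor $\cC(\G')\to\cC(\G)$ is isomorphic to the functor given by (\ref{standard}), for some $f\in\Lambda^2\G'$ and some morphism $\G\to(\G')^f$.

{\rm(iii)} The category $\cC(\G)$ has a fiber functor if and only if $\vp^f=0$ for some $f\in\Lambda^2\G$.
\end{thm}

\begin{proof}
Let $A$ be a local quasi-bialgebra. Since $\Phi\in1+\mm\otimes\mm\otimes\mm$, the graded algebra $\gr A$ is a connected graded bialgebra. It is topologically generated by its elements of degree $1$, and these are primitive. So it is cocommutative. By the Milnor--Moore theorem \cite{MM}, in its dual form for the commutative graded dual, $\gr A$ is the completed enveloping algebra of a positively graded Lie algebra $\mathfrak n$. This Lie algebra is topologically generated in degree $1$, because $\gr A$ is.

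Thus $A$ is a deformation in the category of Example (b). By Theorem \ref{thm:main}, it is isomorphic to a twist of $Q(\G)$, where $\G$ is small and $\gr\G\simeq\mathfrak n$. Since $\mathfrak n$ is generated in degree $1$, the filtration of $\G$ is its closed lower central series, and $\G$ is pronilpotent. With Lemma \ref{lemma:rec}, this proves that the map in (i) is surjective.

Lemma \ref{lemma:rec} and Proposition \ref{prop:twist} give (ii) and the injectivity in (i). Theorem \ref{thm:EH}(ii) shows that the map in (i) is constant on twist classes.

A fiber functor is a tensor functor to $\cC(0)$, the category of finite dimensional vector spaces. A morphism $0\to\G^f$ exists exactly when $\vp^f=0$. So (iii) follows from (ii) and (\ref{standard}).
\end{proof}

\begin{remark}
The bijections of Theorems \ref{thm:main} and \ref{thm:unip} are defined after a choice of $Q$. Part (ii) produces all tensor functors, but we do not determine when two of them are isomorphic.
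\end{remark}

\subsection{Examples}

Let $\G$ be abelian, and let $\mathfrak l$ be its continuous dual. Then (\ref{L2}) says that $\delta$ defines a Lie bracket on $\mathfrak l$, and (\ref{L3}) says that $\vp$ is a $3$-cocycle of $\mathfrak l$. Twists leave $\delta$ unchanged and add an arbitrary coboundary to $\vp$.

So the categories $\cC(\G)$ with $\G$ abelian are classified by the isomorphism classes of pairs $(\mathfrak l,\xi)$, where $\mathfrak l$ is any Lie algebra and $\xi\in H^3(\mathfrak l,\KK)$. A fiber functor exists if and only if $\xi=0$.

A braiding can exist only if $\mathfrak l$ is abelian. Indeed, it conjugates $\Delta$ to $\Delta^{\rm op}$ by an element of $1+\mm\otimes\mm$. This forces $(\Delta-\Delta^{\rm op})(\mm)$ to lie in filtration $3$, so $\delta=0$. The pairs with $\mathfrak l$ nonabelian and $\xi\neq0$ therefore lie outside both classes treated in \cite{EG}.

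By Theorem \ref{thm:unip}, $\dim\G$ is an invariant of $\cC(\G)$. We call it the dimension of the category.

\begin{cor}
Let $\KK$ be algebraically closed. Up to equivalence, the unipotent tensor categories of dimension at most $3$ without a fiber functor are the following:

{\rm(a)} one category for each of the three-dimensional Lie algebras $\mathfrak l$ which are abelian, Heisenberg, or $\KK\ltimes\KK^2$ with eigenvalues $1,-1$;

{\rm(b)} the pairwise inequivalent categories attached to $(\mathfrak{sl}_2,\xi)$, where $\xi$ is a nonzero element of $H^3(\mathfrak{sl}_2,\KK)\simeq\KK$.
\end{cor}

\begin{proof}
If $\dim\G\leq2$, then $\vp=0$. Suppose that $\G$ is the Heisenberg algebra, with generators $x,y$. We have $\CYB(x\wedge y)\neq0$. So for $f=t\,x\wedge y$, the element $\vp^f$ is a polynomial of degree $2$ in $t$, with values in the line $\Lambda^3\G$. It has a root, and a fiber functor exists.

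The remaining case is that of an abelian $\G$ of dimension $3$. Then $H^3(\mathfrak l,\KK)$ is nonzero exactly when $\mathfrak l$ is unimodular, that is, for the four Lie algebras listed. Automorphisms act on this line through the determinant. The determinant takes all nonzero values in case (a), and is identically $1$ in case (b).
\end{proof}

\begin{thebibliography}{CPTVV}

\bibitem[CPTVV]{CPTVV} D. Calaque, T. Pantev, B. To\"en, M. Vaqui\'e, G. Vezzosi, \emph{Shifted Poisson structures and deformation quantization}, J. Topol. 10 (2017), 483--584.

\bibitem[De]{De} P. Deligne, \emph{Cat\'egories tannakiennes}, in: The Grothendieck Festschrift, vol. II, Birkh\"auser, 1990, 111--195.

\bibitem[Dr1]{Dr1} V. Drinfeld, \emph{Quasi-Hopf algebras}, Leningrad Math. J. 1 (1990), 1419--1457.

\bibitem[Dr2]{Dr2} V. Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and on a group closely connected with $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$}, Leningrad Math. J. 2 (1991), 829--860.

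\bibitem[EE]{EE} B. Enriquez, P. Etingof, \emph{On the invertibility of quantization functors}, J. Algebra 289 (2005), 321--345.

\bibitem[EG]{EG} P. Etingof, S. Gelaki, \emph{Quasisymmetric and unipotent tensor categories}, Math. Res. Lett. 15 (2008); arXiv:0708.1487.

\bibitem[EH]{EH} B. Enriquez, G. Halbout, \emph{Quantization of quasi-Lie bialgebras}, J. Amer. Math. Soc. 23 (2010), 611--653.

\bibitem[EK]{EK} P. Etingof, D. Kazhdan, \emph{Quantization of Lie bialgebras, II}, Selecta Math. (N.S.) 4 (1998), 213--231.

\bibitem[MM]{MM} J. Milnor, J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965), 211--264.

\bibitem[Sa]{Sa} \v S. Sak\'alo\v s, \emph{On categories associated to a quasi-Hopf algebra}, arXiv:1402.1393.

\bibitem[Saf]{Saf} P. Safronov, \emph{Poisson-Lie structures as shifted Poisson structures}, Adv. Math. 381 (2021), 107633.

\bibitem[SS]{SS} \v S. Sak\'alo\v s, P. \v Severa, \emph{On quantization of quasi-Lie bialgebras}, Selecta Math. (N.S.) 21 (2015); arXiv:1304.6382.

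\bibitem[Ta]{Ta} M. Takeuchi, \emph{Morita theorems for categories of comodules}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 24 (1977), 629--644.

\end{thebibliography}

\end{document}
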